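# A Bramson formula for arbitrary initial data in the Fisher–KPP equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the solution of the Fisher–KPP equation in $\mathbb R^N$ up to a multiplicative constant, at every point and every time $t\ge2$, for every measurable initial datum with values in $[0,1]$. The formula is an explicit Gaussian integral, and the constant does not depend on the datum. This gives the arrival time of the front up to a bounded error. For general initial sets the best previous error was $o(t)$. We also determine the translation symmetries of all large-time limit profiles. For KPP nonlinearities that are $C^{1,\alpha}$ at $0$, this settles problems of Hamel and Rossi on the logarithmic lag, on flattening and on limit profiles. The main tool is a ballot estimate with a moving barrier, used as in the work of Bezborodov and Gantert on multidimensional branching random walks.

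## 1. Introduction

Let $N\ge1$ and consider
$$u_t=\Delta u+f(u)\quad\text{in }(0,\infty)\times\mathbb R^N,\qquad u(0,\cdot)=u_0,$$
where $u_0:\mathbb R^N\to[0,1]$ is measurable and not a.e. zero. Throughout, $f\in C^1([0,1])$, $f(0)=f(1)=0$, $f>0$ on $(0,1)$, and
$$s-Ms^{1+\alpha}\le f(s)\le s\qquad\text{for some }M>0,\ \alpha\in(0,1].\tag{1}$$
The minimal speed of travelling fronts is $2$. We write $\varphi$ for the corresponding profile. It is unique up to shifts and satisfies $\varphi'<0$.

### Previous results

The position of the front is known up to $O(1)$, or better, for special classes of data.

* **One dimension.** Bramson [Br] found the position $2t-\frac32\log t$ for steep data and treated broad classes of front-like data. PDE proofs are in [HNRR], and in [AGX, Z] for tails of the form $x^ke^{-\lambda x}$.
* **Compact support.** The position is $2t-\frac{N+2}2\log t$ (Gärtner [G]; refinements in [D, RRR]).
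* **Exterior of a ball.** For $f=u-u^2$, the front reaches the centre at time $t$ when the radius is $2t+\frac{N-4}2\log t$. This is Mallein's theorem [M] on branching Brownian motion, refined in [KLZ]. Bezborodov and Gantert [BG] proved the analogue for branching random walks.

For $u_0=\mathbf 1_U$ with $U$ a general thick set, Hamel and Rossi located the front at distance $2t+o(t)$ from $U$; see [HR2, §2]. For subgraphs of logarithmic growth they obtained a one-sided bound on the logarithmic lag and conjectured that it is sharp. They also conjectured that level sets issued from sublinear subgraphs flatten [HR2].

In [HR1] they proved that, for convex and convex-like $U$, all limit profiles are one-dimensional and either constant or strictly monotone. They conjectured that these profiles are $0$, $1$ and shifts of $\varphi$.

Guo, Wang and Zhou [GWZ] recently proved the Hamel–Nadirashvili conjecture [HN] on entire solutions. That result does not locate the front for the Cauchy problem, and we do not use it.

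### New results

Let $G_t(z)=(4\pi t)^{-N/2}e^{-|z|^2/4t}$ and $P_tg=G_t*g$. Put
$$a=P_1u_0,\qquad L(s)=1+\max\{0,\log(1/s)\}.$$
For $t,\beta\ge1$ define
$$H_\beta(t,x)=e^t\int_{\mathbb R^N}G_t(x-y)\,a(y)\,\min\Big\{1,\frac{\beta L(a(y))}{t}\Big\}\,dy,\qquad F=H_1 .$$

**Theorem 1.** There is $C=C(N,f)$ such that, for every $u_0$, every $t\ge1$ and every $x$,
$$C^{-1}\min\{1,H_\beta(t,x)\}\le u(t+1,x)\le C\min\{1,H_\beta(t,x)\},\qquad\text{where }\beta=L(F(t,x)).$$
Moreover, for each $\lambda\in(0,1)$ there is $C_\lambda=C_\lambda(N,f)$ such that $F(t,x)\ge C_\lambda$ implies $u(t+1,x)>\lambda$.

Directly from the definition, for $1\le\beta\le\beta'$ and $s\ge0$,
$$H_\beta\le H_{\beta'}\le\frac{\beta'}{\beta}H_\beta,\qquad F(t+s,x)\ge e^s(1+s)^{-1-N/2}F(t,x).\tag{2}$$
Hence the front reaches $x$ at time $\inf\{t\ge1:F(t,x)\ge1\}+O(1)$, uniformly in $x$ and $u_0$. To my knowledge, an estimate for all data is new even when $N=1$.

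Call a nonempty measurable set $U$ *thick* if there are $R,\delta>0$ with $|U\cap B_R(y)|\ge\delta$ for all $y\in U$. The standing nondegeneracy hypothesis of [HR1] implies thickness. We write $\asymp$ for equality up to multiplicative constants.

**Theorem 2.** Let $u_0=\mathbf 1_U$ with $U$ thick, and set $\zeta(t,x)=t^{-1}e^tP_t\mathbf 1_U(x)$. For $t\ge2$,
$$u\asymp\min\big\{1,\ \zeta\min(t,L(\zeta))\big\},$$
and $u>\lambda$ wherever $\zeta\ge C_\lambda$. If $\varepsilon\le u(t,x)\le1-\varepsilon$, then
$$2t-\tfrac{N+2}2\log t-C_\varepsilon\le\operatorname{dist}(x,U)\le2t+\tfrac{N-4}2\log t+C_\varepsilon.\tag{3}$$
The constants depend on $U$ only through $R$ and $\delta$.

So, whatever the geometry of $U$, the front lies where the solution of the linearized equation is of order $t$. The corrections of Gärtner and of Mallein are the two extreme cases. For $f=u-u^2$, Theorem 2 gives, up to constants, the probability that branching Brownian motion has a particle in $U$ at time $t$.

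**Theorem 3.** Assume also that $f(s)/s$ is nonincreasing. Let $t_n\to\infty$, and suppose that $u(t_n+1+t,x_n+x)\to w(t,x)$ locally uniformly, with $0<w<1$. Let $\pi_n$ be the law of $p=(x_n-y)/(2t_n)$ when $y$ has density proportional to the integrand of $F(t_n,x_n)$.

Then $(\pi_n)$ is tight, and every limit point $\pi$ is carried by the closed unit ball. For $(\tau,\xi)\in\mathbb R\times\mathbb R^N$ the following are equivalent:

1. $w(t+\tau,x+\xi)=w(t,x)$ for all $(t,x)$;
2. $w(k\tau,k\xi)=w(0,0)$ for all $k\in\mathbb Z$;
3. $(1+|p|^2)\tau=p\cdot\xi$ for all $p\in\operatorname{supp}\pi$.

In particular, $w$ is a planar travelling front if and only if $\pi=\delta_p$ with $p\ne0$. Its direction is then $p/|p|$ and its speed is $|p|+1/|p|$.

For the applications let $N\ge2$ and $u_0=\mathbf 1_U$. Let $\Omega(u)$ be the set of locally uniform limits of $u(t_n,x_n+\cdot)$ with $t_n\to\infty$. Call $u$ *asymptotically planar* if every element of $\Omega(u)$ depends on only one linear coordinate. The *opening condition* of [HR1] is
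$$\limsup_{\operatorname{dist}(x,U)\to\infty}\ \sup_{z,\,y}\ \frac{x-z}{|x-z|}\cdot\frac{y-z}{|y-z|}\le0,\tag{O}$$
where $z$ ranges over the points of $\overline U$ nearest to $x$, and $y\in U\setminus\{z\}$. It holds for convex sets.

If $U=\{x_N\le\gamma(x')\}$ with $\gamma$ measurable and locally bounded, then $\partial_{x_N}u<0$, and $u$ decreases from $1$ to $0$ in $x_N$. In that case define $X_\lambda$ by $u(t,x',X_\lambda(t,x'))=\lambda$.

**Corollary 4.** In (b)–(e), assume that $f(s)/s$ is nonincreasing.

**(a) Logarithmic lag.** If $\gamma$ is Lipschitz and $|\gamma(y')|\le K\log(2+|y'|)$, then, locally uniformly in $x'$,
$$X_\lambda(t,x')=2t-\tfrac{N+2}2\log t+\log\int_{\mathbb R^{N-1}}e^{\gamma(y')-|x'-y'|^2/4t}\,dy'+O(1).$$
For any locally bounded $\gamma$ with $\gamma(y')/\log|y'|\to\sigma\in\mathbb R$ as $|y'|\to\infty$,
$$X_\lambda(t,x')=2t-\tfrac12\min\{3-\sigma,\,N+2\}\log t+o(\log t).$$

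**(b) Flattening.** If $\limsup_{|y'|\to\infty}\gamma(y')/|y'|\le0$, then $\nabla_{x'}X_\lambda\to0$ as $t\to\infty$, locally uniformly in $x'$ and $\lambda$. If $(\gamma(x')-\gamma(y'))/|x'-y'|\to0$ as $|x'-y'|\to\infty$, the convergence is uniform in $x'$.

**(c) Limit profiles.** If $U$ is thick and satisfies (O), every element of $\Omega(u)$ is $0$, $1$, or $\varphi(x\cdot\nu+c)$ with $|\nu|=1$ and $c\in\mathbb R$.

**(d) Stability.** If $U$ and $U'$ are thick and at finite Hausdorff distance, one of the two solutions is asymptotically planar if and only if the other is.

**(e)** The connected set $\{x_1\le x_2^2\}\subset\mathbb R^2$ violates (O), but its solution is asymptotically planar.

Parts (a)–(c) prove the conjectures described above for our class of nonlinearities. Parts (d) and (e) answer two further questions from [HR1]. We need the lower bound in (1), whereas [HR1] assumes only $C^1$ regularity. The flattening conjectures were also posed for non-KPP reactions, which we do not treat.

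### The idea

In [BG], following [M], all directions are controlled at once by bending a spherical barrier by a logarithmic amount. A ballot theorem with moving barrier shows that the bending costs only a constant. A path that starts and ends at distances $A_0$ and $A_1$ from the barrier still carries the factor $A_0A_1/t$.

We apply this to the Feynman–Kac paths from a source $y$ to a target $x$, in the spirit of [Br, G]. We show that, for the sources that matter, the whole geometry of $u_0$ bends the barrier by a similarly harmless amount. The two distances turn out to be $L(a(y))$ and $L(u)$, which explains the form of $H_\beta$.

## 2. Preliminaries

Constants $c,C>0$ may change from line to line. In Sections 2–5 they depend only on $N$, $f$ and, where one is fixed, a level $\lambda$. Put
$$\tilde u(s,\cdot)=u(s+1,\cdot),\qquad v(s,\cdot)=e^sP_sa,\qquad V(s)=1-f(s)/s .$$
Then $0\le V(s)\le\min\{1,Ms^\alpha\}$. Since $0\le f(s)\le s$,
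$$e^{-s}v(s,\cdot)\le\tilde u(s,\cdot)\le e\,v(s,\cdot)\qquad(s\ge0).\tag{4}$$

The inequality $\frac{|z-y'|^2}{1+r}\le\frac{|z-y|^2}r+|y-y'|^2$ shows that, for $g\ge0$,
$$P_{1+r}g(z)\ge(1+r)^{-N/2}e^{-|z-y|^2/4r}P_1g(y).$$
Taking $g=u_0$ and $g=u(s,\cdot)$ gives, for $r>0$ and $s\ge0$,
$$v(r,z)\ge(1+r)^{-N/2}e^{r-|z-y|^2/4r}a(y),\tag{5}$$
$$\tilde u(s+r,z)\ge e^{-1}(1+r)^{-N/2}e^{-|z-y|^2/4r}\,\tilde u(s,y).\tag{6}$$

Let $B$ be Brownian motion with generator $\Delta$. We often use the bound $\mathbb P(|B_t|\ge6t)\le Ce^{-8t}$. Fix $(t,x)$ and put $X_s=x+B_{t-s}$. By Itô's formula, for every stopping time $\tau\le t$ of $B$,
$$\tilde u(t,x)=\mathbb E\Big[\tilde u(t-\tau,X_{t-\tau})\exp\Big(\tau-\int_{t-\tau}^tV(\tilde u(s,X_s))\,ds\Big)\Big].\tag{7}$$
Conditionally on $X_0=y$,
$$X_s=y+2ps+b_s,\qquad p=\frac{x-y}{2t},$$
where $b$ is the $N$-dimensional bridge of $B$ from $0$ to $0$ on $[0,t]$.

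## 3. A ballot estimate with a moving barrier

On $[0,t]$ put
$$m(s)=1+\min(s,t-s),\qquad\|b\|=\sup_s|b_s|/m(s)^{11/20}.$$
The following is a Brownian counterpart of the ballot theorem in [BG]. We need it for all endpoint heights and with a random perturbation of the barrier, so we give a proof. It uses the classical device of removing a curved boundary by a change of measure.

**Lemma 5.** Let $t\ge2$, let $\nu$ be a unit vector, and let $h(s)=(1-s/t)A_0+(s/t)A_1$. The following hold with constants depending only on $N$.

(i) If $A_0,A_1>0$, then
$$\mathbb P\big(\nu\cdot b\ge-h+m^{2/5}-2\text{ on }[0,t],\ \|b\|\le C_0\big)\ge c\min\{1,A_0A_1/t\}.$$

(ii) If $A_0,A_1,J\ge1$, then
$$\mathbb P\big(\nu\cdot b\ge-h-J(1+\|b\|)^2m^{1/3}\text{ on }[0,t]\big)\le CJ^{12}A_0A_1/t .$$

*Proof.* **The straight barrier.** The variable $\sup_{s\ge0}|B_s|/(1+s)^{11/20}$ is finite, so it has Gaussian tails by Fernique's theorem. Writing $b_s=B_s-(s/t)B_t$ and using time reversal, we get $\mathbb Ee^{c\|b\|^2}\le C$, uniformly in $t$.

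Let $E_h=\{\nu\cdot b+h>0\text{ on }[0,t]\}$. By reflection, $\mathbb P(E_h)=1-e^{-A_0A_1/t}$. We claim that
$$\mathbb E\big[e^{c\|b\|^2}\mid E_h\big]\le C\qquad\text{for all }A_0,A_1>0.\tag{8}$$
The components of $b$ orthogonal to $\nu$ are independent of $E_h$, so only $\nu\cdot b$ matters.

Given $E_h$, the process $\nu\cdot b+h$ is a three-dimensional Bessel bridge. It therefore has the law of $|l_s+W_s|$, where
$$l_s=(1-s/t)A_0\theta_0+(s/t)A_1\theta .$$
Here $W$ is a three-dimensional bridge from $0$ to $0$, and $\theta_0\in\mathbb S^2$ is fixed. The vector $\theta\in\mathbb S^2$ is independent of $W$, with density proportional to $\exp(A_0A_1\theta_0\cdot\theta/2t)$.

Under the uniform measure on $\mathbb S^2$, $\theta_0\cdot\theta$ is uniform on $[-1,1]$. Hence $\eta=A_0A_1(1-\theta_0\cdot\theta)/2t$ is a standard exponential variable conditioned to be at most $A_0A_1/t$. Also
$$h(s)^2-|l_s|^2=\frac{4s(t-s)}t\,\eta\in[0,4m(s)\eta].$$
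It follows that $\big||l_s+W_s|-h(s)\big|\le|W_s|+2\sqrt{m(s)\eta}$, which proves (8).

**Bending the barrier.** Let
$$g(s)=2\big[(1+s)^{2/5}+(1+t-s)^{2/5}-(1+t)^{2/5}-1\big].$$
Then $g(0)=g(t)=0$, $g\ge0$, and
$$m^{2/5}-2\le g\le2m^{2/5},\qquad|g'|\le m^{-3/5},\qquad|g''|\le m^{-8/5}.$$
By the Cameron–Martin formula and an integration by parts, the law of $b\pm g\nu$ has density
$$D_\pm(b)=\exp\Big(\mp\tfrac12\int_0^tg''\,\nu\cdot b\,ds-\tfrac14\int_0^tg'^2\,ds\Big)$$
with respect to the law of $b$. Since $\frac85-\frac{11}{20}>1$, we have $|\log D_\pm|\le C(1+\|b\|)$.

(i) By (8), there is $C'$ with $\mathbb P(\|b\|\le C'\mid E_h)\ge\frac12$. Take $C_0=C'+2$. The event in (i) contains $\{b-g\nu\in E_h,\ \|b-g\nu\|\le C'\}$, whose probability is
$$\mathbb E[D_-;\,E_h,\ \|b\|\le C']\ge c\,\mathbb P(E_h).$$

(ii) For $n\ge1$ put $q=J(1+n)^2$. Distinguishing the cases $q\le m^{1/15}$ and $q>m^{1/15}$ shows that $qm^{1/3}\le m^{2/5}+q^6$. On $\{n-1\le\|b\|<n\}$, the event in (ii) therefore implies
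$$b+g\nu\in E_{h+q^6+3},\qquad\|b+g\nu\|\ge n-3.$$
By (8) and the bound on $D_+$, this has probability at most
$$Ce^{-n}\,\mathbb P(E_{h+q^6+3})\le Ce^{-n}n^{24}J^{12}A_0A_1/t.$$
Sum over $n$. ∎

## 4. Two preliminary estimates for the equation

The first is a Harnack inequality with the exact exponential rate. Its error is small enough to be absorbed by the moving barrier.

**Lemma 6.** Fix $\lambda\in(0,1)$. There are $r_0$ and $C$ such that, if $\tilde u(t,x)\le\lambda$, $r_0\le r\le t$ and $|z-x|\le7r$, then
$$\tilde u(t-r,z)\le\tilde u(t,x)\exp\Big(-r+\frac{|z-x|^2}{4r}+Cr^{1/3}\Big).$$

*Proof.* Let $\chi$ be the principal Dirichlet eigenfunction of the unit ball, with $\max\chi=\chi(0)=1$, extended by zero. Let $\mu$ be its eigenvalue.

**Step 1.** We show that
$$\tilde u(t-r',x)\le Ce^{-r'/2}\,\tilde u(t,x)\qquad\text{for }C\le r'\le t.\tag{9}$$
Choose $R_0$ with $\mu/R_0^2\le\frac14$, and $\delta\in(0,1)$ with $V\le\frac14$ on $(0,\delta]$. For every $\varepsilon>0$, the function $\min\{\delta,\varepsilon e^{s/2}\}\,\chi((\cdot-x)/R_0)$ is a subsolution. Take $\varepsilon=c\,\tilde u(t-r',x)$. By (6) and comparison, this subsolution lies below $\tilde u(t-r'+1+s,\cdot)$ for all $s\ge0$.

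Every solution with nonzero datum tends to $1$ locally uniformly [AW]. So the solution started from $\delta\chi(\cdot/R_0)$ exceeds $\lambda$ at the origin at all times $s\ge T_\lambda$, for some $T_\lambda$. Since $\tilde u(t,x)\le\lambda$, we must have $\varepsilon e^{(r'-1-T_\lambda)/2}<\delta$ whenever $r'\ge1+T_\lambda$. The subsolution then gives $\tilde u(t,x)\ge\varepsilon e^{(r'-1-T_\lambda)/2}$. This is (9).

**Step 2.** Put
$$R=r^{1/3},\qquad S=r-19R,\qquad q=\frac{x-z}{2S},\qquad k=1-|q|^2-\frac{\mu+1}{R^2}.$$
For large $r$ we have $S\ge r/2$ and $|q|\le7$. Let $\varepsilon=e^{-8R}\min\{\tilde u(t-r,z),e^{-kS}\}$. On the tube $0\le s\le S$, $|y-z-2qs|\le R$, define
$$\underline u(s,y)=\varepsilon\,e^{ks-q\cdot(y-z-2qs)}\,\chi\big((y-z-2qs)/R\big).$$
Then $(\partial_s-\Delta)\underline u=(1-R^{-2})\underline u$ and $\underline u\le e^{-R}$. For large $r$ we have $Me^{-\alpha R}\le R^{-2}$, so $\underline u$ is a subsolution. It vanishes on the lateral boundary. By (6), for large $r$,
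$$\underline u(0,\cdot)\le e^{-R}\tilde u(t-r,z)\le\tilde u(t-r+R,\cdot)\quad\text{on }B_R(z).$$
Comparison and (9) give, for large $r$,
$$e^{-8R}\min\{\tilde u(t-r,z)e^{kS},1\}=\underline u(S,x)\le\tilde u(t-18R,x)\le e^{-8R}\,\tilde u(t,x).$$
As $\tilde u(t,x)<1$, this forces $\tilde u(t-r,z)\le e^{-kS}\tilde u(t,x)$. Finally, $kS\ge r-|z-x|^2/4r-CR$. ∎

The second estimate says that the equation is essentially linear far ahead of the front.

**Lemma 7.** For $t\ge1$ we have $\tilde u(t,x)\ge c\min\{v(t,x),e^{-2t}\}$.

*Proof.* By comparison we may multiply $u_0$ by a constant in $(0,1]$ and assume $v(t,x)\le e^{-2t}$, that is, $P_ta(x)\le e^{-3t}$.

Let $d\mathbb Q=a(X_0)\,d\mathbb P/P_ta(x)$. By (4), (7) and Jensen's inequality,
$$\tilde u(t,x)\ge v(t,x)\exp\Big(-C\int_0^t\mathbb E_{\mathbb Q}\,v(s,X_s)^\alpha\,ds\Big).$$
Nelson's hypercontractive inequality [N], applied to the Gaussian pair $(B_{t-s},B_t)$, states that
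$$\big(P_{t-s}[(P_sa)^{1+\alpha}]\big)^{1/(1+\alpha)}\le\big(P_t[a^q]\big)^{1/q},\qquad q=1+\alpha(1-s/t).$$
Since $a^q\le a$ and $\frac{1+\alpha}q-1\ge\frac{\alpha s}{2t}$,
$$\mathbb E_{\mathbb Q}\,v(s,X_s)^\alpha=e^{\alpha s}\,\frac{P_{t-s}[(P_sa)^{1+\alpha}](x)}{P_ta(x)}\le e^{\alpha s}(P_ta(x))^{\alpha s/2t}\le e^{-\alpha s/2}.$$
The integral in the exponent is therefore bounded. ∎

## 5. Proof of Theorem 1

**Proposition 8.** Fix $\lambda\in(0,1)$. There is $t_0$ such that, if $t\ge t_0$ and $e^{-3t}\le\tilde u(t,x)\le\lambda$, then $\tilde u(t,x)\asymp H_\beta(t,x)$ with $\beta=L(\tilde u(t,x))$.

*Proof.* Write $\tilde u(t,x)=e^{-\Lambda}$, so that $0<\Lambda\le3t$ and $\beta=1+\Lambda$. For a source $y$, with $p=(x-y)/2t$, put
$$\ell=-\log a(y)\ge0,\qquad\Lambda_y=\ell-t(1-|p|^2),$$
$$\rho(y)=e^tG_t(x-y)a(y)=(4\pi t)^{-N/2}e^{-\Lambda_y},\qquad\kappa(y)=\min\Big\{1,\frac{(1+\ell)(1+\Lambda)}t\Big\}.$$
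Then $H_\beta=\int\rho\kappa$.

**Step 1: the relevant sources.** Let $Y=\{y:\ |p|\le3,\ \Lambda_y\le\Lambda+t^{1/3}\}$. Then
$$\int_{Y^c}\rho\le C\big(t^{N/2}e^{-t^{1/3}}+e^{-4t}\big)e^{-\Lambda}.\tag{10}$$
For large $t_0$ this is at most $e^{-\Lambda}/20$.

Let $y\in Y$. Lemma 6 with $r=t$ and $z=y$, together with $a\le\tilde u(0,\cdot)$, gives $\Lambda_y\ge\Lambda-Ct^{1/3}$. Hence
$$|\Lambda_y-\Lambda|\le Ct^{1/3}\qquad(y\in Y).\tag{11}$$
In particular, for large $t_0$,
$$y\in Y,\ |p|\le\tfrac12\quad\Longrightarrow\quad\ell\ge t/2.\tag{12}$$
Let $h(s)=(1-s/t)\ell+(s/t)\Lambda$. Since $t(1-|p|^2)=\ell-\Lambda_y$, (11) gives
$$\begin{aligned}\ell-s(1-|p|^2)&=h(s)+O(m(s)^{1/3})&&(s\le t/2),\\ \Lambda+(t-s)(1-|p|^2)&=h(s)+O(m(s)^{1/3})&&(s\ge t/2).\end{aligned}\tag{13}$$

**Step 2: the upper bound.** Near the target we use a logarithmically bent spherical barrier. The union bound over spherical caps in [BG] is replaced by the standard Gaussian mixture of exponential martingales,
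$$\mathcal M_r=(1+r)^{-N/2}\exp\frac{|B_r|^2}{4(1+r)}.$$
It is a positive martingale with $\mathcal M_0=1$. Let $\tau_1$ be the first $r\in[0,t/2]$ with $\mathcal M_r\ge4e^{r+\Lambda}$, and let $E$ be the event that there is no such $r$. By optional stopping,
$$\mathbb E[e^{\tau_1};E^c]\le e^{-\Lambda}/4.$$

Near the source, the barrier is defined by the linear solution itself. Let $s_*$ be the largest $s\in[1,t/2]$ with $v(s,X_s)\ge e^{s^{1/3}}$, and let $s_*=0$ if there is none. In both cases
$$\tilde u(s_*,X_{s_*})\le e^{1-s_*^{1/3}}\,v(s_*,X_{s_*}).$$
This follows from $\tilde u\le1$ in the first case and from (4) in the second.

Set $\tau=\tau_1$ on $E^c$ and $\tau=t-s_*$ on $E$. This is a stopping time of $B$. By (7), $V\ge0$ and the strong Markov property,
$$e^{-\Lambda}\le\tfrac14e^{-\Lambda}+e^{t+1}\,\mathbb E\big[a(X_0)e^{-s_*^{1/3}};E\big].$$
Condition on $X_0$ and use (10). This gives
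$$e^{-\Lambda}\le2e\int_Y\rho(y)K(y)\,dy,\qquad K(y)=\mathbb E\big[e^{-s_*^{1/3}}\mathbf 1_E\mid X_0=y\big]\le1 .$$
It suffices to prove $K\le C\kappa$ on $Y$. By (12) we may assume $\frac12\le|p|\le3$. Let $j\ge1$ be an integer. On $E\cap\{s_*<j\}$ we have the following three bounds.

* Let $s\ge t/2$ and $r=t-s$. Then $B_r=b_s-2pr$, so
$$\frac{|B_r|^2}{4(1+r)}\ge-p\cdot B_r-(1+r)|p|^2=(r-1)|p|^2-p\cdot b_s .$$
Since $\mathcal M_r<4e^{r+\Lambda}$, (13) gives $p\cdot b_s\ge-h-Cm^{1/3}$.

* Let $j\le s\le t/2$. By (5),
$$s^{1/3}>\log v(s,X_s)\ge-\ell+s(1-|p|^2)-p\cdot b_s-\frac{|b_s|^2}{4s}-\frac N2\log(1+s).$$
So (13) gives $p\cdot b_s\ge-h-C(1+\|b\|)^2m^{1/3}$.

* Let $s\le\min(j,t/2)$. Then $|p\cdot b_s|\le3(1+j)\|b\|$.

With $\nu=p/|p|$, these combine to
$$\nu\cdot b\ge-2(1+h)-Cj(1+\|b\|)^2m^{1/3}\quad\text{on }[0,t].$$
By Lemma 5(ii),
$$K(y)\le C\sum_{j\ge1}e^{-(j-1)^{1/3}}j^{12}\,\frac{(1+\ell)(1+\Lambda)}t .$$
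Since also $K\le1$, we get $K\le C\kappa$. Hence $e^{-\Lambda}\le CH_\beta$.

**Step 3: the lower bound.** We first discard the sources that are dominated by their neighbours. Let $\omega(y)=c_N(1+|y|)^{-N-1}$ have integral $1$. Call $y$ *good* if
$$((\rho\kappa)*\omega)(y)\le2\rho(y)\kappa(y).$$
The integral of $\rho\kappa$ over the other points is at most $\frac12\int(\rho\kappa)*\omega=\frac12H_\beta$. By (10), the set $Y'$ of good points of $Y$ satisfies
$$\int_{Y'}\rho\kappa\ge\tfrac12H_\beta-e^{-\Lambda}.\tag{14}$$
Fix $y\in Y'$. For every $y'$ we have $\kappa(y')\ge\min\{1,\beta/t\}\ge\kappa(y)/(1+\ell)$. Therefore
$$(\rho*\omega)(y)\le2(1+\ell)\rho(y).\tag{15}$$

Condition on $X_0=y$. Let $\nu=p/|p|$, or any unit vector if $p=0$. By Lemma 5(i), the event
$$\Gamma=\Big\{\nu\cdot b\ge-\frac{1+h}{12}+m^{2/5}-2\text{ on }[0,t],\ \ \|b\|\le C_0\Big\}$$
has probability at least $c\kappa(y)$. We show that the absorption in (7) is bounded on $\Gamma$.

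*The range $1\le s\le t/2$.* Put $s'=s(t-s)/t\in[s/2,s]$. The formula for the density of a Brownian bridge gives, for every $y'$,
$$G_s(X_s-y')\,G_{t-s}(x-X_s)=G_t(x-y')\,G_{s'}(\xi),\qquad\xi=b_s+(1-s/t)(y-y').$$
On $\Gamma$,
$$1+|y-y'|\le1+2|b_s|+2|\xi|\le Cm\,(1+|\xi|/\sqrt{s'}),$$
so $G_{s'}(\xi)\le Cm^{N+1}\omega(y-y')$. Integrate against $a(y')\,dy'$ and use (15):
$$\begin{aligned}v(s,X_s)&\le Cm^{N+1}(1+\ell)\,\frac{e^{s-t}\rho(y)}{G_{t-s}(x-X_s)}\\&\le Cm^{N+1}(1+\ell)\exp\Big(-\ell+s(1-|p|^2)-p\cdot b_s+\frac{|b_s|^2}{4(t-s)}\Big).\end{aligned}$$
In this range $h\ge\ell/2$, so $\log(1+\ell)\le h/4+C$. By (4) and (13),
$$\log\tilde u(s,X_s)\le-\tfrac34h-p\cdot b_s+Cm^{1/3}.\tag{16}$$

*The range $t/2\le s\le t-r_1$.* Here $r_1\ge r_0$ is a constant such that $C_0(1+r)^{11/20}\le r$ for $r\ge r_1$. With $r=t-s$ we have $|X_s-x|=|b_s-2pr|\le7r$. Lemma 6 gives
$$\log\tilde u(s,X_s)\le-\Lambda-r(1-|p|^2)-p\cdot b_s+\frac{|b_s|^2}{4r}+Cr^{1/3}.$$
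By (13), (16) holds in this range too.

On $\Gamma$ we have $-p\cdot b_s\le h/4+7-|p|m^{2/5}$. In both ranges, therefore,
$$\log\tilde u(s,X_s)\le-\tfrac12h-|p|m^{2/5}+Cm^{1/3}\le-\tfrac14m^{2/5}+Cm^{1/3}.$$
When $|p|\le\frac12$, the last step uses $h\ge(t-s)/2\ge(m-1)/2$, which follows from (12).

Since $V(\tilde u)\le\min\{1,M\tilde u^\alpha\}$, we conclude that $\int_0^tV(\tilde u(s,X_s))\,ds\le C$ on $\Gamma$. Now (7) with $\tau=t$ gives
$$e^{-\Lambda}\ge c\int_{Y'}\rho\kappa .$$
With (14), this yields $H_\beta\le Ce^{-\Lambda}$. ∎

**Proof of Theorem 1.** Fix $\lambda$ and suppose $\tilde u(t,x)\le\lambda$. We claim that $\tilde u\asymp H_{L(\tilde u)}$ at $(t,x)$. There are three cases.

* If $1\le t\le t_0$, both sides are comparable to $v$, by (4).
* If $t\ge t_0$ and $\tilde u<e^{-3t}$, then $L(\tilde u)\ge t$, so $H_{L(\tilde u)}=v$. For $t_0$ large, Lemma 7 and (4) give $\tilde u\asymp v$.
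* The remaining case is Proposition 8.

In particular, $\tilde u\le\lambda$ implies that $F$ is bounded by a constant depending only on $N,f,\lambda$. This proves the last assertion of the theorem.

Now take $\lambda=\frac12$ and suppose $\tilde u(t,x)>\frac12$. By continuous dependence on the datum, there is $\theta\in(0,1)$ such that the datum $\theta u_0$ gives the value $\frac12$ at this point. By the claim and (2), $F\ge c$ for that datum. The map $s\mapsto s\min\{1,L(s)/t\}$ is nondecreasing, so $F\ge c$ for $u_0$ as well.

Thus $\tilde u\asymp\min\{1,H_{L(\tilde u)}\}$ everywhere. By (2),
$$c\min\{1,F\}\le\tilde u\le CL(\tilde u)F\le CF/\tilde u.$$
Hence $L(\tilde u)\asymp L(F)$, and (2) allows us to replace $L(\tilde u)$ by $L(F)$. ∎

## 6. Proof of Theorem 2

Let $t\ge1$. We evaluate $v$, $F$ and $H_\beta$ at $(t,x)$, and $\zeta$ at $(t+1,x)$. Then $\zeta=ev/(t+1)$. Put $\beta=L(F)$.

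If $v<e^{-t}$, then $\beta\ge t$ and $L(\zeta)\ge t$. So $H_\beta=v\asymp t\zeta$, as required.

Suppose $v\ge e^{-t}$. By thickness, $L(a(y))\le C(1+|y-y'|^2)$ for all $y\in\mathbb R^N$ and $y'\in U$. Hence
$$\begin{aligned}tF&\le Ce^t\int_U\int_{\mathbb R^N}G_t(x-y)G_1(y-y')(1+|y-y'|^2)\,dy\,dy'\\&\le Ce^t\int_UG_{t+1}(x-y')\Big(1+\frac{|x-y'|^2}{(t+1)^2}\Big)dy'\le Cv+Ce^{-7t}\le Cv.\end{aligned}$$
The second inequality uses the second moment of a Brownian bridge. The third splits the integral at $|x-y'|=6(t+1)$.

Since $L\ge1$, we also have $F\ge v/t$. Therefore
$$F\asymp\zeta\qquad\text{whenever }v\ge e^{-t}.\tag{17}$$
Moreover $v\min\{1,\beta/t\}\le H_\beta\le\min\{v,\beta F\}$, so $H_\beta\asymp\zeta\min(t,L(\zeta))$. Theorem 1 now gives the first two assertions.

If $\varepsilon\le u(t,x)\le1-\varepsilon$, it follows that $P_t\mathbf 1_U(x)\asymp te^{-t}$. Let $d=\operatorname{dist}(x,U)$. For bounded $t$ this bounds $d$, and (3) follows. For large $t$, thickness gives
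$$P_t\mathbf 1_U(x)\ge ct^{-N/2}e^{-(d+R+1)^2/4t},$$
which yields the lower bound in (3). In particular $d\ge t$, and so
$$P_t\mathbf 1_U(x)\le\mathbb P(|B_t|\ge d)\le C(d^2/t)^{(N-2)/2}e^{-d^2/4t}.$$
This gives first $d\le3t$, and then the upper bound in (3). ∎

## 7. Proof of Theorem 3

**Step 1: passing to the limit in Theorem 1.** By Theorem 1, $F_n=F(t_n,x_n)$ stays in a compact subset of $(0,\infty)$. Let $Y_n$ be the set $Y$ of Section 5 for the point $(t_n,x_n)$. By (10), the random point $y$ lies in $Y_n$ with probability tending to $1$. By (11), uniformly on $Y_n$,
$$L(a(y))/t_n=1-|p|^2+o(1).\tag{18}$$
So $(\pi_n)$ is tight and its limit points are carried by $\{|p|\le1\}$. Pass to a subsequence with $\pi_n\to\pi$ and $F_n\to F_\infty$.

Fix $(t,x)$ and $\beta\ge1$. Uniformly for $|p|\le3$,
$$\frac{e^{t_n+t}G_{t_n+t}(x_n+x-y)}{e^{t_n}G_{t_n}(x_n-y)}\longrightarrow e^{(1+|p|^2)t-p\cdot x}.$$
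The region $|p|>3$ contributes $o(1)$ to $H_\beta(t_n+t,x_n+x)$, by the Gaussian tail bound. The ratio of the cut-off factors in $H_\beta(t_n+t,\cdot)$ and in $F(t_n,\cdot)$ equals
$$(1+o(1))\max\{1,\min(\beta,\,t_n/L(a(y)))\}.$$
Using (18), we obtain
$$H_\beta(t_n+t,x_n+x)\longrightarrow Z_\beta(t,x):=F_\infty\int\min\Big\{\beta,\frac1{1-|p|^2}\Big\}\,e^{(1+|p|^2)t-p\cdot x}\,\pi(dp).$$
Theorem 1 and (2) now give, on all of $\mathbb R\times\mathbb R^N$,
$$w\asymp\min\{1,Z_{L(Z_1)}\},\qquad Z_1>C_\lambda\ \Rightarrow\ w\ge\lambda .\tag{19}$$

**Step 2: (1)⇒(2)⇒(3).** The first implication is trivial. Under (2), the sequence $Z_1(k\tau,k\xi)$, $k\in\mathbb Z$, is bounded by (19). By the formula for $Z_1$, this boundedness is equivalent to (3). (In this step and the next, (1)–(3) denote the items of Theorem 3.)

**Step 3: (3)⇒(1).** We use a multiplicative variant of the sliding arguments of [BH, HNRR]. Let $T$ be the translation by $(\tau,\xi)$. All the $Z_\beta$ are $T$-invariant, so (19) gives
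$$C^{-1}w\le w\circ T^k\le Cw\qquad\text{for all }k\in\mathbb Z.\tag{20}$$
Let $\theta=\sup w/(w\circ T)$, and suppose $\theta>1$. Choose space-time points $Q_j$ with $w(Q_j)/w(TQ_j)\to\theta$ and $w(Q_j)\to\eta\in[0,1]$.

Because $\pi$ has bounded support, (19) shows that the functions $w(Q_j+\cdot)/w(Q_j)$ are locally bounded above and below, uniformly in $j$. By parabolic estimates, a subsequence converges to a positive entire solution of
$$W_t=\Delta W+g(\eta W)W.$$
Here $g(s)=f(s)/s$, extended by $g(0)=1$ and by $g=0$ on $[1,\infty)$. The function $g$ is nonincreasing, and $s\mapsto g(\eta s)s$ is Lipschitz.

Since $\theta>1$, the function $\theta\,W\circ T$ is a supersolution of this equation. It lies above $W$ and touches it at the origin. By the strong maximum principle, $W=\theta\,W\circ T$ on $\{t\le0\}$. Hence
$$W(k\tau,k\xi)=\theta^{-k}W(0,0)\qquad\text{for all }k\in\mathbb Z\text{ with }k\tau\le0.$$
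This contradicts (20), which $W$ inherits. So $w\le w\circ T$. The same argument for $T^{-1}$ gives equality.

**Step 4: fronts.** If $\pi=\delta_p$ with $p\neq0$, then $w$ is a function of $p\cdot x-(1+|p|^2)t$. By (19) it tends to $1$ and $0$ at the two ends, so it is the stated front.

Conversely, let $w$ be a front with direction $\nu$ and speed $c$. Then item 3 holds whenever $\xi\cdot\nu=c\tau$. This forces $c\,p=(1+|p|^2)\nu$ on $\operatorname{supp}\pi$. The map $p\mapsto p/(1+|p|^2)$ is injective on the closed unit ball, so $\pi$ is a Dirac mass at a nonzero point. ∎

## 8. Proof of Corollary 4

**(a)** A Lipschitz subgraph is thick. Let $I$ be the integral in the statement, so that $c\le I\le Ct^C$. For $\eta=O(\log t)$, one coordinate $B^{(N)}$ of $B$ satisfies
$$\mathbb P(B^{(N)}_t\ge2t+\eta)\asymp t^{-1/2}e^{-t-\eta}.$$
The region $|x'-y'|>6t$ contributes $O(e^{-7t})$ to both $\zeta$ and $I$. Hence, for $z=O(\log t)$ and large $t$,
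$$\zeta(t,x',2t+z)\asymp t^{-(N+2)/2}e^{-z}I.$$
Theorem 2 and monotonicity in $x_N$ give the first formula.

For $\gamma=\sigma\log(2+|y'|)+\text{const}$, the integral $I$ is of order $t^{(\sigma+N-1)/2}$, $\log t$ or $1$, according as $\sigma>1-N$, $\sigma=1-N$ or $\sigma<1-N$. The second formula follows by comparison with the graphs $(\sigma\pm\varepsilon)\log(2+|y'|)\pm C_\varepsilon$.

**A common step for (b)–(e).** By parabolic estimates, every sequence $u(t_n+1+\cdot,x_n+\cdot)$ with $t_n\to\infty$ has a subsequence that converges locally uniformly, together with its spatial gradient, to an entire solution $w$. By the strong maximum principle, $w\equiv0$, $w\equiv1$ or $0<w<1$.

In the last case, pass to a subsequence with $\pi_n\to\pi$. We have $a(y)\le Ce^{-\operatorname{dist}(y,U)^2/8}$, so (18) gives $\operatorname{dist}(y,U)\le C\sqrt{t_n}$ on $Y_n$. Therefore
$$\text{each }p\in\operatorname{supp}\pi\text{ satisfies }|p|\le1\text{ and }p=\lim\frac{x_n-y_n}{2t_n}\text{ for some }y_n\in U.\tag{21}$$
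If $U$ is thick, (3) also gives $d_n:=\operatorname{dist}(x_n,U)\sim2t_n$.

**(b)** Take $t_n\to\infty$, $\lambda_n\to\lambda\in(0,1)$ and $x_n=(x_n',X_{\lambda_n}(t_n+1,x_n'))$. Under the first hypothesis let $(x_n')$ be bounded and put $c_n=0$. Under the second let $(x_n')$ be arbitrary and put $c_n=\gamma(x_n')$. In both cases, for each $\varepsilon>0$ and uniformly in $n$,
$$\gamma(y')-c_n\le\varepsilon|y'-x_n'|+C_\varepsilon\quad\text{for all }y',\qquad\gamma-c_n\ge-C\quad\text{on }B_1(x_n').$$

By the second inequality, $U$ contains a unit ball at bounded distance from $(x_n',c_n)$, together with all its downward translates. Compare $u$ with the solutions started from these balls and apply Theorem 2 to them. This gives $x_{n,N}-c_n\ge(2-o(1))t_n$.

By the first inequality, the points $y_n$ in (21) satisfy $y_{n,N}-c_n\le o(t_n)$. So $p_N\ge1$ on $\operatorname{supp}\pi$, and $\pi$ is the Dirac mass at $(0,\dots,0,1)$. By Theorem 3, $w=\varphi(x_N-2t+c)$. Since $\varphi'<0$,
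$$\nabla_{x'}X_{\lambda_n}=-\nabla_{x'}u/\partial_{x_N}u\longrightarrow0$$
along the subsequence. The original sequence was arbitrary, so (b) follows.

**(c)** Suppose $0<w<1$. Let $z_n\in\overline U$ be nearest to $x_n$. After extraction, $(x_n-z_n)/d_n\to\nu$. Take $p$ and $y_n$ as in (21). Since $d_n\sim2t_n$, we have $|p|=1$. If $p\ne\nu$, then
$$\frac{x_n-z_n}{d_n}\cdot\frac{y_n-z_n}{|y_n-z_n|}\longrightarrow\nu\cdot\frac{\nu-p}{|\nu-p|}=\frac{|\nu-p|}2>0,$$
contradicting (O). Hence $\pi=\delta_\nu$, and Theorem 3 gives $w=\varphi(x\cdot\nu-2t+c)$.

**(d)** Primes refer to $U'$. For some $R'$ we have $\mathbf 1_{U'}\le C\,\mathbf 1_U*\mathbf 1_{B_{R'}}$. Also $G_t(x-y')\le CG_t(x-y)$ when $t\ge1$, $|y-y'|\le R'$ and $|x-y'|\le6t$. Hence $\zeta'\le C\zeta+Ce^{-7t}$, and the same holds with $\zeta$ and $\zeta'$ exchanged.

Take a nonconstant element $w'(0,\cdot)$ of $\Omega(u')$. Let $w$ be a limit of $u$ along a subsequence of the same points. By (17), $F(t_n,x_n)\asymp1$. So $w(0,0)>0$. By (2) and Theorem 1, $w(-s,0)<1$ for large $s$. Thus $0<w<1$.

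Applying (17) again gives $Z_1\asymp Z_1'$ on $\mathbb R\times\mathbb R^N$. By Steps 2 and 3 of Section 7, $w(0,\cdot)$ is invariant under translation by $\xi$ exactly when $Z_1(0,k\xi)$ is bounded in $k\in\mathbb Z$. The same holds for $w'$ and $Z_1'$. So $w(0,\cdot)$ and $w'(0,\cdot)$ have the same translation symmetries, and if the first is one-dimensional, so is the second. Exchanging $U$ and $U'$ completes the proof.

**(e)** The set $U=\{x_1\le x_2^2\}$ is thick. The point $(n,0)$ has two nearest points in $U$, in asymptotically opposite directions, so (O) fails.

Suppose $0<w<1$, and take $p$ and $y_n$ as in (21). We have
$$d_n\le\sqrt{x_{n,1}}-|x_{n,2}|,$$
and $|y_{n,1}-x_{n,1}|\le2d_n\le2\sqrt{x_{n,1}}$ for large $n$. Hence
$$|y_{n,2}|\ge\sqrt{y_{n,1}}\ge\sqrt{x_{n,1}}-2,\qquad\text{so}\qquad|y_{n,2}-x_{n,2}|\ge d_n-2.$$
Therefore $p=(0,\pm1)$. By Theorem 3, $w$ does not depend on $x_1$. ∎
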